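# Undecidability below log n on trees: round elimination and the power of randomness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two undecidability results for locally checkable labelling problems on trees. First, constant-time solvability is undecidable for input-free problems on 3-regular trees. Hence no algorithm decides whether round elimination ever reaches a zero-round solvable problem. Second, on trees of maximum degree 3 with inputs, it is undecidable whether the randomised complexity is $O(\log\log n)$ or $\Omega(\log n)$. Hence no algorithm decides whether randomness helps.

## 1. Introduction

A *locally checkable labelling problem* (LCL) is given by finite input and output alphabets and a finite list of allowed labelled balls of a fixed radius [NS]. In the LOCAL model, an $r$-round algorithm computes the output of a vertex from its radius-$r$ ball and the number $n$ of vertices. Deterministic algorithms have unique identifiers from a polynomial range. Randomised algorithms have private random bits and fail with probability at most $1/n$.

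On bounded-degree trees, every solvable LCL has one of the following complexities (see [GRB, Corollary 1.2] and the references there):

$$O(1),\qquad \Theta(\log^*n),\qquad \begin{matrix}\Theta(\log\log n)\text{ randomised,}\\ \Theta(\log n)\text{ deterministic,}\end{matrix}\qquad \Theta(\log n),\qquad \Theta(n^{1/k}). \tag{1}$$

Randomness helps only in the third class. A basic question is whether the class of a given problem can be computed.

### Previous results

Naor and Stockmeyer [NS] proved that constant-time solvability is undecidable on general graphs. On trees, Chang and Pettie [CP] and Chang [Ch] showed how to decide whether the complexity is $O(\log n)$ and, if it is not, how to compute the exponent $k$. This left the three boundaries below $\Theta(\log n)$.

Reznik [Re] recently showed that the first boundary is undecidable, answering [GRB, Question 1.7]. His result, as stated in his abstract, concerns trees of *maximum* degree 3, even without input labels. In that setting the constraints may refer to the shape of the tree, and the shape can encode inputs.

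On *regular* trees with unconstrained leaves this encoding is unavailable, and classification is known to be easier. For rooted regular trees all the classes are decidable. For unrooted regular trees the upper boundaries are decidable in polynomial time [B1, B2], whereas they are EXPTIME-hard on general trees [Ch]. Deciding constant-time solvability on unrooted regular trees is posed as an open problem in both [B1] and [B2].

I know of no previous undecidability result on trees for the second or third boundary, with or without inputs.

### New results

A *regular tree* is a finite tree with all degrees in $\{1,3\}$. A *node–edge problem* consists of a finite alphabet, a set $\mathcal N$ of 3-element multisets and a set $\mathcal E$ of 2-element multisets. A solution labels the half-edges so that each vertex of degree 3 sees a member of $\mathcal N$ and each edge sees a member of $\mathcal E$. There are no inputs.

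**Theorem 1.** From a finite set $\tau$ of Wang tiles one can compute a node–edge problem $\Pi_\tau$ with the following properties on regular trees.

* (a) If $\tau$ does not tile the plane, then $\Pi_\tau$ is solvable in $O(1)$ rounds, even with port numbers in place of identifiers.
* (b) If $\tau$ tiles the plane, then $\Pi_\tau$ has complexity $\Theta(\log^*n)$.

Tileability is undecidable [Be], so constant-time solvability on regular trees is undecidable. By Brandt's theorem [Br], $r$ steps of round elimination give a zero-round solvable problem exactly when the original problem is solvable in $r$ rounds from port numbers and an edge orientation. So it is undecidable whether round elimination ever reaches such a problem.

**Theorem 2.** From a two-counter machine $M$ one can compute an LCL $\Lambda_M$ with inputs that has the following properties on trees of maximum degree 3.

* (a) If $M$ accepts, then $\Lambda_M$ has randomised complexity $\Theta(\log\log n)$ and deterministic complexity $\Theta(\log n)$.
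* (b) If $M$ rejects, then $\Lambda_M$ has randomised complexity $\Omega(\log n)$.

Machines start with both counters zero, and they accept or reject by halting in a designated state. Since they simulate Turing machines [Mi], no decidable set separates the accepting machines from the rejecting ones. So the third boundary in (1) is undecidable, and so is the question whether randomness helps.

The second boundary, $O(\log^*n)$ versus deterministic $\Omega(\log n)$, is not settled here. Neither is the version of Theorem 2 for input-free regular trees.

### Method

The starting point is the approach of Hofmann, Neves and Nora [HNN, §§3.3 and 4]. They obtain the space of all behaviours of a system, its final coalgebra, as a compact codirected limit. They impose constraints by passing to a largest subcoalgebra.

We apply this to the views of a network. We impose a closed condition that is not locally checkable, chosen so that it is undecidable whether the condition can hold everywhere. If it cannot, compactness puts a violation within some uniform distance $N$ of every vertex. In Theorem 1 the condition says that certain walks return to the same behaviour. In Theorem 2 it says that a system of linear inequalities is solvable, and there $N$ can be read off from the running time of $M$.

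The bound $N$ is not computable. The main work is therefore to certify violations with an alphabet independent of $N$. Theorem 1 does this by colour reduction, and removes inputs by writing them into the cycles of a quotient of the tree. Theorem 2 pools a sparse random sample of violations into one integer flow of bounded size.

### Standard tools

We use (1) and the following three results.

* **Symmetry breaking** [Li]. On graphs of constant maximum degree $\Delta$, a proper $(\Delta+1)$-colouring and a maximal independent set can be found in $O(\log^*n)$ rounds.
* **Distributed local lemma** [FG]. Consider at most $n$ bad events determined by independent variables. Suppose each has probability at most $P$ and shares variables with at most $d=O(1)$ others. If $P(3d)^{32}<1$, then an assignment avoiding them all can be found in $2^{O(\sqrt{\log\log n})}=o(\log n)$ rounds on the dependency graph, with high probability.
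* **Sinkless orientation** [B3, GS]. Orienting the edges so that every vertex of degree 3 has an outgoing edge has randomised complexity $\Theta(\log\log n)$ on trees of maximum degree 3.

"With high probability" means with failure probability at most $n^{-c}$, for any chosen constant $c$. Cubic graphs may have loops and parallel edges, and in Section 2 they may be infinite. We write $B(v,r)$ for the ball of radius $r$ around $v$.

## 2. Proof of Theorem 1

### 2.1 The space of views

A *port numbering* of a cubic graph numbers the half-edges at each vertex by $[3]=\{1,2,3\}$. If port $i$ of $v$ is joined to port $j$ of $v'$, we write $v\cdot i=v'$ and call $j$ the *arrival port*. This makes the vertex set a coalgebra for the functor $FX=([3]\times X)^3$. Put

$$Z=\lim\,(1\leftarrow F1\leftarrow F^21\leftarrow\cdots).$$

This is a Stone space: it is compact Hausdorff and has a basis of clopen sets. The functor $F$ preserves the limit, so $Z$ is the final $F$-coalgebra. This is the classical polynomial case of [HNN, §3.3].

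Concretely, an element of $F^r1$ is a *view of depth $r$*: it lists the arrival ports along all port words of length at most $r$. The maps $z\mapsto z\cdot i$ on $Z$ are continuous. Every port-numbered cubic graph has a view map $\beta$ into $Z$, with $\beta(v\cdot i)=\beta(v)\cdot i$.

By compactness, a continuous map from $Z$ to a finite set depends only on the view of some finite depth. Its composite with $\beta$ can therefore be computed in constant time from port numbers.

### 2.2 A parity problem on Stone spaces

Let $S=\{\pm e_1,\pm e_2\}\subset\mathbb Z^2$. A *grid structure* on a Stone space $X$ consists of arbitrary continuous maps

$$m_s:X\to X\quad(s\in S),\qquad \mathrm{tile}:X\to\tau\cup\{\bot\},\qquad b:X\to\mathbb F_2 .$$

Let $\mathcal R$ consist of the four words $(s,-s)$ and the word $(e_1,e_2,-e_1,-e_2)$. For $w\in\mathcal R$, let $m_w$ apply the corresponding maps from left to right.

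Call $x$ *matched* if, for $i=1,2$, the values $\mathrm{tile}(x)$ and $\mathrm{tile}(m_{e_i}x)$ are tiles that fit in direction $e_i$. We seek labellings $c_w:X\to\{0,1\}^4$ for $w\in\mathcal R$, and $f_s:X\to\mathbb F_2$ for $s\in S$, that satisfy the following at every $x$.

> **(∗)** If $x$ is matched and $c_w(x)=c_w(m_wx)$ for all $w\in\mathcal R$, then
> $$b(x)=\sum_{s\in S}\bigl(f_s(x)+f_s(m_sx)\bigr).$$

The next lemma is the colour reduction of Cole and Vishkin [CV], applied to a colouring that need not be proper. Pawlowski [Pa, Lemma 3.7] uses a related compression for modal unification.

**Lemma 3.** Let $m:X\to X$ be continuous, and let $K\subseteq X$ be a compact set containing no fixed point of $m$. There is a continuous $c:X\to\{0,1\}^4$ with $c(x)\ne c(mx)$ for all $x\in K$.

*Proof.* Each $x\in K$ is separated from $mx$ by a clopen set, and the same set works on a neighbourhood of $x$. Compactness gives a map $c:X\to\{0,1\}^k$ with the required property, for some $k\geq4$.

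Suppose $k\ge5$. Put $c'(x)=(i,c_i(x))$, where $i$ is the first coordinate in which $c(x)$ and $c(mx)$ differ. Put $c'(x)=\star$ if there is no such coordinate. The map $c'$ is continuous.

If $c'(x)=(i,c_i(x))$, then $c'(mx)\neq c'(x)$, since equality would give $c_i(mx)=c_i(x)$. So $c'$ again has the required property. It takes at most $2k+1\le2^{k-1}$ values, so we can decrease $k$ and repeat. ∎

**Proposition 4.** If $\tau$ does not tile the plane, then every grid structure admits continuous $c_w,f_s$ satisfying (∗) everywhere.

*Proof.* Let $E$ be the closed set of matched points fixed by all $m_w$, $w\in\mathcal R$. Define a decreasing sequence of closed sets by

$$E_0=E,\qquad E_{k+1}=E\cap\bigcap_{s\in S}m_s^{-1}(E_k).$$

Their intersection is the largest subcoalgebra inside $E$, that is, the largest subset of $E$ closed under all $m_s$. On it the maps $m_s$ define an action of $\mathbb Z^2$, and reading the tiles along an orbit gives a tiling of the plane. So the intersection is empty. By compactness, some $E_k$ is empty.

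Let $I$ be the vector space of continuous functions $X\to\mathbb F_2$ that agree on $E$ with $\sum_s(f_s+f_s\circ m_s)$ for some continuous $f_s$. We show by induction on $k$ that every continuous function vanishing on $E_k$ belongs to $I$. The case $k=0$ is clear.

Suppose a continuous function vanishes on $E_{k+1}$. Its support is clopen and is covered by the open sets $X\setminus E$ and $m_s^{-1}(X\setminus E_k)$. Partition the support into finitely many clopen pieces, each inside one of these sets. It suffices to show that $1_K\in I$ for each piece $K$.

This is clear if $K\subseteq X\setminus E$. Otherwise $m_s(K)$ is a compact subset of $X\setminus E_k$ for some $s$. Choose a clopen $W$ with $m_s(K)\subseteq W\subseteq X\setminus E_k$, and put

$$f=1_W\cdot(1_K\circ m_{-s}).$$

By induction, $f\in I$. For $x\in E$ we have $m_{-s}m_sx=x$, so $f(m_sx)=1_W(m_sx)1_K(x)=1_K(x)$. Thus $1_K$ agrees on $E$ with $f+(f+f\circ m_s)$, and $1_K\in I$. This completes the induction.

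Since some $E_k$ is empty, $b\in I$. Fix functions $f_s$ witnessing this. The matched points at which the equation in (∗) fails form a clopen set disjoint from $E$. Partition this set into clopen sets $K_w$ such that $m_w$ has no fixed point in $K_w$. Apply Lemma 3 to $m_w$ and $K_w$ to obtain $c_w$. Then the hypothesis of (∗) fails wherever its conclusion does. ∎

### 2.3 Writing inputs into an unlabelled graph

Let $\Gamma$ be a finite set. Choose distinct binary code words for its elements, all of the same length $\ell$ and all beginning with $01$.

Let $H$ be a cubic graph whose half-edges are labelled by $\Gamma$. We build an unlabelled cubic graph $H^\#$.

* The vertices of $H$ are called *hubs*.
* Each edge is subdivided by $2\ell$ *path vertices*. The $\ell$ nearest to either end represent, starting from that end, the code word of the corresponding half-edge.
* A path vertex representing 0 is joined to a new *bud*, which is a vertex with a loop.
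* A path vertex representing 1 is joined to a new *fork*, which is a vertex joined to two new buds.

The hubs and path vertices form the *core*.

**Lemma 5.** From $\Gamma$ one can compute a procedure that inspects a view of bounded depth and has the following property. For every $H$, **every** port numbering of $H^\#$, and every vertex $v$, it decides from $\beta(v)$ whether $v$ is a hub. If so, it finds for each port the label of that half-edge and the port word leading to the hub at its other end.

*Proof.* For distinct ports $i,j$, say that $v$ is *$(i,j)$-straight for $r$ steps* if the first $r$ steps of the walk $v,\ v\cdot i,\ v\cdot ii,\dots$ all have arrival port $j$. Such a walk does not backtrack.

If such a walk enters a bud along its non-loop edge, it cannot stay straight for another step. Indeed, $j$ is then the non-loop port of the bud, and the next step goes round the loop and arrives at a loop port.

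Call $v$ *flat* if, for some $i\ne j$, it is both $(i,j)$-straight and $(j,i)$-straight for two steps. A bud is flat, by its two loop ports. A fork is not flat, because one of any two of its ports leads to a bud.

Put $L=2\ell+5$. We claim that $v$ is a bud if and only if the three ports can be named $i,j,k$ so that:

1. $v$ is both $(i,j)$-straight and $(j,i)$-straight for $L$ steps;
2. with $v_t=v\cdot i^t$, the vertices $v_t\cdot k$ for $0\le t\le L$ are all flat or all non-flat.

A bud passes this test with its loop ports as $i,j$, since then $v_t=v$. A fork fails condition 1.

Suppose a core vertex satisfies condition 1. A straight walk that leaves the core enters a bud at once or one step later. Hence $v_0,\dots,v_{L-2}$ lie in the core. Some $v_t$ with $t\le2\ell$ is a hub, and then $v_{t+1}$ and $v_{t+2}$ represent 0 and 1. At both of these vertices the ports $i,j$ are core edges. So $v_{t+1}\cdot k$ is a bud and $v_{t+2}\cdot k$ is a fork, and condition 2 fails. This proves the claim.

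Thus buds can be recognised from views of bounded depth. Forks are the non-buds with two bud neighbours. Path vertices are the remaining vertices that have a bud or fork neighbour, and that neighbour gives their bit. All other vertices are hubs. Views record arrival ports, so the procedure can follow a subdivided edge without backtracking and read its code word. ∎

Given $\theta:\mathbb Z^2\to\tau$ and $b:\mathbb Z^2\to\mathbb F_2$, define a labelled hexagonal lattice $H(\theta,b)$. It has vertices $u^+,u^-$ for each $u\in\mathbb Z^2$. An edge of colour 0 joins $u^+$ to $u^-$. For $i=1,2$, an edge of colour $i$ joins $u^-$ to $(u+e_i)^+$. A half-edge at $u^\pm$ is labelled by its colour, the sign, $\theta(u)$ and $b(u)$. The label set $\Gamma$ depends only on $\tau$.

We now define a grid structure on $Z$. Run the procedure of Lemma 5 on $z\in Z$. If it reports a hub of sign $+$, read off $\mathrm{tile}(z)$ and $b(z)$. Let $\pi_{e_i}(z)$ be the port word that follows colour 0 and then colour $i$, and let $\pi_{-e_i}(z)$ follow colour $i$ and then colour 0. In all other cases, or if any decoding step fails, use tile $\bot$, bit 0 and empty words.

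These data depend on a view of computable depth. So the maps $m_s(z)=z\cdot\pi_s(z)$ are continuous.

On any port-numbered cubic graph, put $m_s(v)=v\cdot\pi_s(\beta v)$ and pull back $\mathrm{tile}$ and $b$ along $\beta$. Then $\beta\circ m_s=m_s\circ\beta$. By Lemma 5, under every port numbering of $H(\theta,b)^\#$,

$$m_s(u^+)=(u+s)^+,\qquad \mathrm{tile}(u^+)=\theta(u),\qquad b(u^+)=b(u). \tag{2}$$

### 2.4 The problem and the upper bounds

Consider this task on a cubic graph: *output a port numbering and vertex labels $c_w,f_s$ such that (∗) holds at every vertex, with respect to the output port numbering.*

Whether (∗) holds at $v$ depends only on the labelled view of $v$ of some computable depth $\rho\ge1$. Here a labelled view also records the vertex label reached by each port word.

We put the task into node–edge form. A half-edge label is a pair $(i,y)$, where $i\in[3]$ and $y$ is a labelled view of depth $\rho$.

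* The allowed vertex multisets are $\{(1,y),(2,y),(3,y)\}$, where $y$ satisfies (∗) at its root.
* An edge $\{(i,y),(j,y')\}$ is allowed if branch $i$ of $y$ has arrival port $j$ and equals $y'$ truncated to depth $\rho-1$, and the same holds with the two sides exchanged.

A solution of the task gives a node–edge solution. Conversely, a node–edge solution specifies a port numbering and, through the roots of the views, a vertex labelling. By induction on $r\le\rho$, the claimed views agree with the true labelled views to depth $r$. So (∗) holds everywhere.

Let $\Pi_\tau$ be the union of this problem with proper vertex 4-colouring, on disjoint alphabets. On a connected graph, a solution of $\Pi_\tau$ solves one of the two problems. The colouring option shows that $\Pi_\tau$ is always solvable in $O(\log^*n)$ rounds.

Suppose $\tau$ does not tile the plane. Apply Proposition 4 to $Z$. Keep the given port numbering and use the labels $c_w\circ\beta$ and $f_s\circ\beta$. This solves $\Pi_\tau$ in constant time on every cubic graph. On a regular tree, each leaf simulates two further infinite branches with a fixed port numbering. This proves Theorem 1(a).

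### 2.5 The lower bound

The following lemma combines the Ramsey argument of [NS] with the ordering argument of [GHS].

**Lemma 6.** Suppose a node–edge problem has a deterministic constant-time algorithm on regular trees. Then it has a rule of constant radius that solves it on every cubic graph, given a port numbering and an orientation of the edges.

*Proof.* Let the algorithm take $r$ rounds, and let $a_r$ be the size of a radius-$r$ ball in the infinite cubic tree. Colour each $a_r$-element set of identifiers by the following table: for every port-numbered, linearly ordered radius-$r$ ball, record the output at the centre when these identifiers are assigned in order.

The number of colours is independent of $n$. For large even $n$, Ramsey's theorem gives $a_{r+1}$ identifiers all of whose $a_r$-subsets have the same table. Any ordered, port-numbered ball of radius $r+1$ can be given these identifiers and placed in the interior of an $n$-vertex regular tree. So the common table solves the problem on the infinite cubic tree, for every port numbering and every linear order.

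Fix a left-invariant linear order on the free group with generators $x_{ij}$, $i,j\in[3]$. In an oriented, port-numbered cubic graph, label an edge directed from port $i$ to port $j$ by $x_{ij}$. A non-backtracking walk spells a reduced word, since a cancellation would require leaving through the arrival port.

On the universal cover, put $u<v$ if the path from $u$ to $v$ spells a positive element. This is a linear order, and its restriction to a ball is determined by the ports and orientations in that ball. Apply the table. The result is invariant under deck transformations, so it descends to a solution on the graph. ∎

Now let $\theta$ be a tiling, and suppose $\Pi_\tau$ is solvable in constant time. Consider

$$G_0=H(\theta,0)^\#,\qquad G_1=H(\theta,1_{\{0\}})^\# .$$

These graphs coincide outside finite sets. Give them ports and orientations that also coincide outside finite sets. Lemma 6 yields solutions on $G_0$ and $G_1$ that agree at all but finitely many hubs.

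Both graphs are connected and have loops, so neither solution is a proper colouring. Each therefore satisfies (∗) for its own output port numbering. By (2), each $u^+$ is matched and is fixed by every $m_w$. So the equation in (∗) holds at each $u^+$ in both graphs.

Let $g_s(u)$ be the difference between the two values of $f_s(u^+)$. Each $g_s$ has finite support, and

$$1_{\{0\}}(u)=\sum_{s\in S}\bigl(g_s(u)+g_s(u+s)\bigr).$$

Summing over $u\in\mathbb Z^2$ gives $1=0$ in $\mathbb F_2$, a contradiction. By (1) and the upper bound, the complexity is $\Theta(\log^*n)$. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

### 3.1 Pooling certificates

A *flow* $\varphi$ is an antisymmetric real function on directed edges. Its divergence $\operatorname{div}\varphi(x)$ is the net outflow at $x$.

Suppose each vertex knows a nearby configuration of charges with positive total. Adding up a single configuration along a tree may need a flow as large as the configuration. The next proposition certifies many configurations together, using a flow whose bound does not depend on their size.

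**Proposition 7.** For every $N$ there is $g$ such that the following task can be solved with high probability in $o(\log n)$ rounds on $n$-vertex cubic graphs of girth at least $g$.

Each vertex $v$ is given an integer-valued function $q_v$ supported in $B(v,N)$, with

$$|q_v|\le11,\qquad t_v:=\sum_xq_v(x)\ge1 .$$

The task is to find a vertex set $A$, an integer flow $\varphi$, and a partition of the vertices into rooted subtrees of size bounded in terms of $N$, such that:

1. $|A\cap B(x,N)|\le200$ for every $x$;
2. $|\varphi|\le2220$;
3. the *surplus* $\sigma=\sum_{v\in A}q_v-\operatorname{div}\varphi$ is positive at every root and zero elsewhere.

*Proof.* Let $k$ be large in terms of $N$, and put $p=2^{-k}$ and $R=3k$. Implicit constants in Step 1 depend on $N$ but not on $k$. Take $g$ large in terms of $k$, so that the balls used in Steps 1 and 2 are trees. Ties are broken by identifiers, which can be drawn at random.

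**Step 1: a fractional flow with positive surplus everywhere.**

For each $v$, define a flow $D_v$ that pushes $q_v$ outwards in the tree $B(v,R)$, rooted at $v$. The root sends half of its charge to each of two neighbours. Every other vertex of depth less than $R$ adds its charge to its inflow and sends half of the sum to each child. Amounts may be negative.

By induction, $|D_v|\le11$. Beyond depth $N$ there are no charges, so the flow halves at each level. Thus an edge $e$ leading to depth $j$ satisfies $|D_v(e)|\le11\cdot2^{N+1-j}$. A fixed edge leads to depth $j$ for exactly $2^j$ choices of $v$. Therefore

$$\sum_v|D_v(e)|=O(k). \tag{3}$$

We have $\operatorname{div}D_v=q_v-r_v$, where $r_v$ is supported at distance exactly $R$ from $v$ and $|r_v|=O(2^{-R})$. There are $3\cdot2^{R-1}$ vertices at distance $R$ from any $x$, so

$$\sum_vr_v(x)^2=O(2^{-3k}). \tag{4}$$

Also let $\psi_v$ be the unique flow on the tree $B(v,N)$ with $\operatorname{div}\psi_v=q_v-t_v1_{\{v\}}$. It is integer-valued, and $\sum_v|\psi_v(e)|=O(1)$ for each edge $e$.

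Put each vertex $v$ into $A$ independently with probability $p$, and let $\xi_v$ be the indicator of this event. Define

$$\varphi=\sum_v(\xi_v-p)D_v+p\sum_v\psi_v .$$

Taking divergences, the surplus is

$$\sigma(x)=p\,t_x+\sum_v(\xi_v-p)\,r_v(x). \tag{5}$$

Call $x$ *bad* if one of the following holds:

* $|A\cap B(x,N)|>200$;
* $\sum_v\xi_v|D_v(e)|/11>200$ for some edge $e$ at $x$;
* $\bigl|\sum_v(\xi_v-p)r_v(x)\bigr|>p/2$.

By the Chernoff bound, a sum of independent $[0,1]$-valued variables with mean $\mu$ exceeds 200 with probability at most $\mu^{200}$. In the first two cases $\mu=O(k2^{-k})$, using (3) for the second. By (4) and Hoeffding's inequality, the third case has probability at most $2\exp(-\Omega(2^k))$. So $x$ is bad with probability at most

$$P=O(k^{200}2^{-200k}).$$

Whether $x$ is bad depends only on the variables in $B(x,R)$. The dependency degree is therefore at most $d=3\cdot2^{6k}$, and $P(3d)^{32}=O(k^{200}2^{-8k})$. This is less than 1 for large $k$.

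Fix such a $k$. The dependency graph lies in a fixed power of our graph, so the distributed local lemma finds a set $A$ with no bad vertex in $o(\log n)$ rounds. By (3) and (5), if $k$ was chosen large enough,

$$|\varphi|\le2201,\qquad p/2\le\sigma\le1,\qquad \varphi\text{ takes values in }2^{-4k}\mathbb Z .$$

The set $A$ now stays fixed. Whenever we change $\varphi$, the surplus changes accordingly.

**Step 2: concentrating the surplus.**

Put $\ell=10/p$. In $O(\log^*n)$ rounds, choose a maximal set of centres at pairwise distances greater than $2\ell$. Assign each vertex to its nearest centre, breaking ties by the centres' identifiers. Each cell is a tree of radius at most $2\ell$ that contains a ball of radius $\ell$. So its total surplus is at least 5.

If one of our trees has total surplus greater than 16, then some edge splits it into two parts, each of surplus at least 5. Otherwise every edge would have exactly one side of surplus less than 5. Direct each edge away from that side. At a sink, the total surplus would be at most $1+3\cdot5=16$, a contradiction.

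Splitting repeatedly gives subtrees, called *clusters*, with total surplus between 5 and 16. Each has at most $K=32/p$ vertices.

Choose a root in each cluster, and send all of the cluster's surplus to the root along the cluster's edges. This changes $\varphi$ by at most 16 on each edge and keeps its values in $2^{-4k}\mathbb Z$. Now $|\varphi|\le2217$, the surplus is at least 5 at each root, and it is zero elsewhere.

**Step 3: rounding.**

We remove one binary digit at a time, as in Cohen's flow rounding [Co], and cut long paths into short ones as in [HKP]. The additional requirement here is that each cluster pays for only one cut per digit.

Suppose $\varphi$ takes values in $\varepsilon\mathbb Z$, where $\varepsilon=2^{-j}\le1/2$, and $\sigma=0$ away from the roots. Call an edge *odd* if $\varphi/\varepsilon$ is odd on it. At a non-root, $\operatorname{div}\varphi=\sum_{v\in A}q_v$ is an integer, hence an even multiple of $\varepsilon$. So each non-root meets zero or two odd edges.

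Let each cluster pick one of its vertices uniformly at random. Consider each path of odd edges that has exactly $L$ vertices, none of them a root. Its bad event is that none of its vertices is picked.

Such a path meets at least $L/K$ clusters, so its bad event has probability at most $(1-1/K)^{L/K}$. Each vertex lies on at most $L$ such paths, so there are at most $n$ events and the dependency degree is at most $KL^2$. For a large constant $L$ the distributed local lemma applies, and we avoid all these events in $o(\log n)$ rounds.

Cut the graph of odd edges at the roots and at the picked vertices. It falls into edge-disjoint paths and cycles of bounded length. Orient each of them and add $\varepsilon$ units of flow along it. Now $\varphi$ takes values in $2\varepsilon\mathbb Z$.

The surplus has changed by at most $3\varepsilon$ at a root, by $0$ or $\pm2\varepsilon$ at a picked non-root, and nowhere else. Send the surplus of each picked non-root to its root along the cluster. The flow stays in $2\varepsilon\mathbb Z$, and again $\sigma=0$ away from the roots.

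In this stage the flow changes by at most $3\varepsilon$ on each edge, and each root loses at most $5\varepsilon$ of surplus. Perform the stages for $\varepsilon=2^{-4k},\dots,1/2$. Their number is constant, and these values of $\varepsilon$ sum to less than 1. The final flow is integral with $|\varphi|\le2220$, and every root still has positive surplus. ∎

### 3.2 The problem $\Lambda_M$

Let $M$ have initial state $s_0$, accepting state $s_+$ and rejecting state $s_-$. In a non-halting state, the state and the two zero tests determine the next state and counter increments $d_1,d_2\in\{-1,0,1\}$. A zero counter is never decremented.

**Input.** Each vertex $x$ has a state of $M$, a *zero flag*, a bit $b(x)$, and a *name* from a set of size $2^{32}$. It also has five *pointers*: $\mathrm{home}$, $\mathrm{next}$, $\mathrm{pred}$, $c_1$ and $c_2$. A pointer at $x$ is a name. It refers to the unique vertex of $B(x,15)$ with that name, and is undefined if there is no unique such vertex.

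The input specifies a system of inequalities in real unknowns $h(x)$, one for each vertex. We add a symbol $o$ with $h(o)=0$. The vertex $x$ contributes the following.

* **(I1)** $h(x)\ge0$. If the zero flag of $x$ is set, then $h(x)=0$. Otherwise $h(x)=h(\mathrm{pred}\,x)+1$.
* **(I2)** The vertex $\mathrm{home}\,x$ must have state $s_0$, and $h(c_i\,\mathrm{home}\,x)=0$ for $i=1,2$.
* **(I3)** Suppose $x$ has a non-halting state. Let $(s',d_1,d_2)$ be the transition determined by that state and the zero flags of $c_1x$ and $c_2x$. Then $\mathrm{next}\,x$ must have state $s'$, and $h(c_i\,\mathrm{next}\,x)=h(c_ix)+d_i$ for $i=1,2$.

If a required pointer is undefined, a requirement on states fails, or $x$ has state $s_+$, then $x$ instead contributes the false inequality $h(o)-h(o)\ge1$.

Write each equation as two inequalities. Then each vertex contributes at most 11 inequalities $\iota$, each of the form

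$$h(y_\iota)-h(z_\iota)\ge d_\iota,\qquad d_\iota\in\{-1,0,1\}.$$

They are determined by the input within distance 30, and involve only $o$ and vertices within that distance.

**Output.** The output consists of a multiplier $\lambda_\iota\in\{0,\dots,200\}$ for each inequality, an integer flow $\varphi$ with $|\varphi|\le2220$, a set $J$ of edges, and an orientation of the edges.

**Constraints.** The following must hold at each vertex $x$ whose radius-60 ball contains only vertices of degree 3.

* **(C1)** The coefficient of $h(x)$ in $\sum_\iota\lambda_\iota\bigl(h(y_\iota)-h(z_\iota)\bigr)$ is zero.
* **(C2)** The surplus $\sigma(x)=\sum_{\iota\text{ at }x}\lambda_\iota d_\iota-\operatorname{div}\varphi(x)$ is non-negative.
* **(C3)** If $\sigma(x)=0$, then $\deg_J(x)\equiv b(x)\pmod2$.
* **(C4)** The vertex $x$ has an outgoing edge.

This is an LCL computable from $M$. It has a solution on every finite tree: take $\lambda=\varphi=0$, orient the tree towards a leaf, and choose $J$ working towards that leaf.

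### 3.3 If $M$ accepts

Suppose $M$ accepts after $T$ steps, and put $N=15(T+3)$. Consider any input on a cubic graph of large girth.

**Lemma 8.** For each vertex $v$ there is a set $C_v$ of inequalities, contributed by vertices of $B(v,N)$, whose left sides sum to zero and whose right sides sum to at least 1.

*Proof.* Suppose some $h$ satisfies all inequalities contributed in $B(v,N)$. Put $x_0=\mathrm{home}\,v$ and $x_{t+1}=\mathrm{next}\,x_t$. We claim that, for $t\le T$, the state of $x_t$ and the numbers $h(c_1x_t),h(c_2x_t)$ form the $t$-th configuration of $M$.

For $t=0$ this is (I2). By (I1), applied at $c_ix_t$ and at its $\mathrm{pred}$ target, the zero flag of $c_ix_t$ is set exactly when $h(c_ix_t)=0$. So (I3) gives the induction step. All the vertices used lie in $B(v,N)$. Hence $x_T$ has state $s_+$ and contributes a false inequality, a contradiction.

So this finite system has no solution. Regard each inequality $\iota$ as an arc from $z_\iota$ to $y_\iota$ of weight $d_\iota$. If no directed cycle had positive weight, then the maximum weight of a walk ending at each point would give a solution, after subtracting its value at $o$. So some simple directed cycle, possibly a loop, has positive weight. Let $C_v$ be its set of arcs. ∎

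Each $v$ finds such a set $C_v$ in constant time. Let $q_v(x)$ be the sum of $d_\iota$ over the members of $C_v$ contributed by $x$. These functions satisfy the hypotheses of Proposition 7. Apply it, and put

$$\lambda_\iota=|\{v\in A:\iota\in C_v\}|\le200 .$$

Constraint (C1) holds because the left sides in each $C_v$ cancel. The surplus in (C2) is the surplus of Proposition 7, so (C2) holds.

For (C3), use only edges inside the clusters. Working from the leaves of a cluster to its root, include the edge from a vertex to its parent exactly when this is needed to give the vertex the right parity. Roots have positive surplus, so they have no parity constraint.

We have solved (C1)–(C3) in $o(\log n)$ rounds on cubic graphs whose girth is at least some constant $g$. To treat a tree, fix a finite cubic graph of girth at least $g$ and subdivide one of its edges. At each missing edge of the tree, attach a copy of this graph by its subdividing vertex, with arbitrary inputs.

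The result is a cubic graph of girth at least $g$ with $O(n)$ vertices, which the tree simulates with constant overhead. The balls at which constraints are imposed in the tree are unchanged. So the solution restricts to the tree.

Constraint (C4) is solved by sinkless orientation. Thus $\Lambda_M$ has randomised complexity $o(\log n)$. Conversely, an algorithm for $\Lambda_M$ solves sinkless orientation, after extending the tree virtually by 61 levels. So it needs $\Omega(\log\log n)$ rounds. By (1), $\Lambda_M$ lies in the third class. This proves Theorem 2(a).

### 3.4 If $M$ rejects

Suppose $M$ rejects after $T$ steps. We construct finite cubic graphs of logarithmic girth on which $\Lambda_M$ has no solution.

**A consistent pointer structure.** Take a complete binary tree of height $T$. A vertex at height $t$ represents the $t$-th configuration of $M$ and carries its state. Its $\mathrm{next}$ pointer goes to its parent, if it has one.

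For each such vertex and each counter $i$, with value $a\le t$, add a private chain of $a+1$ vertices. The pointer $c_i$ goes to the start of this chain. The chain is linked by $\mathrm{pred}$, and its vertices have state $s_-$ and $h$-values $a,a-1,\dots,0$. Give the configuration vertices the value $h=0$. Set the zero flag exactly where $h=0$.

The total number of vertices is at most

$$\sum_{t=0}^T2^{T-t}(2t+3)\le10\cdot2^T .$$

So we can give every vertex a home among the $2^T$ leaves of the binary tree, using each leaf at most ten times. Unused pointers refer to their own vertex. Then (I1)–(I3) hold everywhere, and no vertex has state $s_+$.

**A cubic graph.** Draw an edge for each pointer between distinct vertices. This gives a connected multigraph of maximum degree at most 14. Replace each vertex of degree $j$ by a cycle of length $j$, with one of its edges at each cycle vertex. Call the resulting cubic graph $G$.

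One vertex of each cycle represents the original vertex. The others get state $s_-$, value $h=0$, a set zero flag, the same home as the representative, and otherwise pointers to themselves. Every pointer is realised by a walk in $G$ of length at most $7+1+7=15$. Fix such walks.

**Covers of large girth.** We use the construction of Margulis [Ma]. The fundamental group of $G$ is a finitely generated free group, so it embeds in $\mathrm{SL}_2(\mathbb Z)$. Label the edges of a spanning tree by the identity. Orient the other edges and label them by the corresponding free generators.

Let $G_m$ have vertex set $V(G)\times\mathrm{SL}_2(\mathbb Z/m)$. An edge from $u$ to $v$ labelled $U$ joins $(u,Y)$ to $(v,YU)$. Then $G_m$ covers $G$ and has $O(m^4)$ vertices.

A cycle of length $j$ in $G_m$ projects to a non-backtracking closed walk in $G$. The product of the labels on this walk is not the identity, but is congruent to the identity modulo $m$. So it has an entry of absolute value at least $m-1$. Its entries are at most exponential in $j$. Hence $G_m$ has girth $\Omega(\log m)$.

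Lift the states, flags, pointer walks and values $h$ to $G_m$. Choose names greedily so that vertices within distance 30 have different names, and express the pointers by these names. The lifted $h$ satisfies every inequality. Put $b=1$ at exactly one vertex.

**There is no solution on $G_m$.** If there were, (C1) would give

$$\sum_x\sigma(x)=\sum_\iota\lambda_\iota d_\iota\le\sum_\iota\lambda_\iota\bigl(h(y_\iota)-h(z_\iota)\bigr)=0 .$$

By (C2), $\sigma$ would vanish everywhere. By (C3), the edge set $J$ would have exactly one vertex of odd degree, which is impossible in a finite graph.

**Transfer to trees.** Let $n$ be large and put $m=\lfloor n^{1/5}\rfloor$. Then $G_m$ has fewer than $n$ vertices and girth $\Omega(\log n)$.

Suppose a randomised algorithm solves $\Lambda_M$ on $n$-vertex trees in $r\le\delta\log n$ rounds, where $\delta>0$ is a sufficiently small constant depending on $M$. Each ball of radius $r+61$ in $G_m$ is a tree with fewer than $n$ vertices. With its inputs, it occurs in some $n$-vertex tree of maximum degree 3.

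Run the algorithm on $G_m$ with size parameter $n$. The constraints at any one vertex fail with probability at most $1/n$. By the union bound, $G_m$ has a solution, a contradiction. This proves Theorem 2(b). ∎
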